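\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}

\title[On exact logarithms of flows]{On exact logarithms of flows:\\ two exponentials and one commutator}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The flow of a time dependent vector field usually has no logarithm, even for short times. This paper shows that two logarithms are enough. On any closed manifold, every diffeomorphism which is $C^{1}$-close to the identity is the composition of the time one maps of two smooth time independent vector fields. On spheres, and on $\R^{n}$ $(n\geq2)$ with compact supports, the same holds for every diffeomorphism isotopic to the identity. The two fields are conjugate up to sign, so each of these diffeomorphisms is a single commutator. In particular $\mathrm{Diff}^{\infty}(S^{n})_{0}$ for $n\geq 1$ and $\mathrm{Diff}_{c}^{\infty}(\R^{n})_{0}$ for $n\geq2$ have commutator width one.
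\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}\label{sec.1}

Throughout, $M$ is a connected $n$-dimensional manifold with empty boundary, and all maps and vector fields are $C^{\infty}$. Composition is written as juxtaposition, $1$ is the identity map, and $[a,b]=aba^{-1}b^{-1}$. A \textbf{ball} in $M$ is an open set diffeomorphic to $\R^{n}$. A \textbf{disc} is a smoothly embedded copy of the closed unit ball of $\R^{n}$.

\begin{definition}[Flows and exponentials]\label{def.flow}
If $Y_{t}$ is a time dependent vector field supported in a fixed compact set, its \textbf{flow} $\mu_{t}^{Y}$ is determined by
\[
\frac{d}{dt}\mu_{t}^{Y}=Y_{t}\circ\mu_{t}^{Y}\quad\text{and}\quad\mu_{0}^{Y}=1 .
\]
The \textbf{exponential} $e^{X}$ of a time independent field $X$ is its time one map. For a diffeomorphism $a$ we set $\Ad_{a}X=a_{\ast}X\circ a^{-1}$, so that $e^{\Ad_{a}X}=ae^{X}a^{-1}$.
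\end{definition}

\begin{notation}[Diffeomorphism groups]\label{not.group}
For an open set $U\subset M$, let $G(U)$ be the group of all $\mu_{1}^{Y}$ with $Y$ compactly supported in $U$. Thus $G:=G(M)$ is the group $\mathrm{Diff}_{c}^{\infty}(M)_{0}$. We write $f\sim g$ if $f=aga^{-1}$ for some $a\in G$.
\end{notation}

The \textbf{logarithm problem} asks for a vector field $Z_{t}$ with $\mu_{t}^{Y}=e^{Z_{t}}$. The expansion of Magnus \cite{Magnus} and Strichartz \cite{Strichartz} solves it as a formal series. Driver \cite{Driver} proved global estimates, for the flow and for its differential, of the error made by truncating that series. The error cannot be removed by a better choice of $Z_{t}$. The diffeomorphisms which embed in a flow are meager in the $C^{1}$ topology (Palis \cite{Palis}), and they contain no $C^{\infty}$-neighborhood of the identity (see Kopell \cite{Kopell} and Grabowski \cite{Grabowski}). Here is the simplest of the classical obstructions.

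\begin{example}[One exponential is not enough]\label{ex.one}
If $f=e^{Z}$ and $f^{k}(x)=x\neq f(x)$, then $f^{k}$ fixes the whole non-constant flow line through $x$. Now take the rotation through $2\pi/k$, cut off inside a chart if $n\geq2$, and perturb it so that one orbit of period $k$ is nondegenerate. For large $k$ this gives diffeomorphisms, as $C^{\infty}$-close to $1$ as we wish, which are not exponentials.
\end{example}

The exact form of the logarithm problem is therefore to decide how many exponentials are needed. Finitely many suffice, because $G$ is simple by Thurston's theorem \cite{Thurston}. (See \cite{AC} for a version in control theory.) On a torus, Herman \cite{Herman71} writes each diffeomorphism $C^{\infty}$-close to $1$ as a translation composed with a conjugate of a translation. On the circle this holds globally by \cite{Herman79}. These products of two exponentials come from small divisor theory and depend on the group structure of the torus. For a general closed manifold, the closest earlier result appears to be that of Haller, Rybicki and Teichmann \cite{HRT}. They write each diffeomorphism $C^{\infty}$-close to $1$ as a product of four commutators $[h_{i},e^{X_{i}}]$, and hence of eight exponentials.

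The parallel question for commutators has its own literature. Burago, Ivanov and Polterovich \cite{BIP} and Tsuboi \cite{Tsuboi08} showed that two commutators suffice in $G(\R^{n})$ and that a bounded number, at most four, suffice in $G(S^{n})$. For homeomorphisms of spheres, Tsuboi \cite{Tsuboi13} reduced the number to one. His argument uses the topological conjugacy of maps with one source and one sink. Smooth conjugacy of such maps is obstructed by a functional modulus, the Mather invariant \cite{Mather,BCVW}.

We show that in all of these settings the answer is two exponentials and one commutator.

\subsection{Exact logarithm theorems}\label{sec.1.1}

\begin{notation}[Norms]\label{not.norm}
Fix a proper embedding of $M$ in a Euclidean space. For $f:M\rightarrow M$ let
\[
\Vert f\Vert_{0}:=\sup_{x\in M}|f(x)-x|\quad\text{and}\quad
\Vert f\Vert_{1}:=\Vert f\Vert_{0}+\sup_{v\in TM,\ |v|=1}|f_{\ast}v-v| .
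\]
\end{notation}

\begin{definition}[Splitting]\label{def.split}
We say that $f$ is \textbf{split by} $g\in G$ if $f=H^{-1}F$ for some $F\sim g$ and $H\sim g$.
\end{definition}

Equivalently, $gf^{\prime}\sim g$ for some $f^{\prime}\sim f$. If $f$ is split by $e^{X}$, then there are $a,b\in G$ such that
\begin{equation}
f=e^{-\Ad_{a}X}\,e^{\Ad_{b}X}=\left[e^{-\Ad_{a}X},\,ba^{-1}\right]. \label{e.main}
\end{equation}
So $f$ is both a product of two exponentials and a single commutator in $G$.

\begin{theorem}[Near the identity]\label{thm.local}
Let $n\geq2$ and let $K\subset M$ be compact. There exist $\eta>0$ and a compactly supported vector field $X$ such that every diffeomorphism $f$ which is supported in $K$ and satisfies $\Vert f\Vert_{1}<\eta$ is split by $e^{X}$.
\end{theorem}

When $M$ is closed we take $K=M$, and $X$ is then the gradient of a Morse function. No smallness is needed in the next two theorems.

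\begin{theorem}[Euclidean spaces]\label{thm.euclid}
For $n\geq2$ there is a compactly supported vector field $X$ on $\R^{n}$ such that every $f\in G(\R^{n})$ is split by $e^{X}$.
\end{theorem}

\begin{theorem}[Spheres]\label{thm.sphere}
Let $n\geq1$ and let $\Delta(x)=2x$ be the dilation of $S^{n}=\R^{n}\cup\{\infty\}$. Then every $f\in G(S^{n})$ is split by $\Delta$.
\end{theorem}

The dilation is the exponential of a smooth field on $S^{n}$, and it is conjugate to its inverse by a rotation. Hence the simple group $G(S^{n})$ is the square of one conjugacy class.

\begin{corollary}[Two logarithms]\label{cor.flow}
Let $M$ be a circle or have dimension at least two, and let $Y$ be as in Definition \ref{def.flow}. For every sufficiently small $t$ there are compactly supported time independent fields $A$ and $B$, depending on $t$, such that
\[
\mu_{t}^{Y}=e^{A}e^{B}.
\]
If $M$ is a sphere or a Euclidean space, this holds for every $t$.
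\end{corollary}

\begin{proof}
We have $\mu_{t}^{Y}\in G$ and $\Vert\mu_{t}^{Y}\Vert_{1}\rightarrow0$ as $t\rightarrow0$. Apply the three theorems and Eq. (\ref{e.main}).
\end{proof}

By \cite[Theorem 1.8]{Driver}, ``sufficiently small'' only requires that the integral $\int_{0}^{t}(\sup|Y_{s}|+\sup|\nabla Y_{s}|)\,ds$ be less than a constant which depends on the Riemannian metric and on the compact set supporting $Y$.

\begin{remark}[Sharpness and scope]\label{rem.scope}
Two exponentials are needed by Example \ref{ex.one}. Smallness cannot be dropped from Theorem \ref{thm.local}, since on a closed oriented surface of positive genus the commutator length of $G$ is unbounded, by Bowden, Hensel and Webb \cite{BHW}. We do not claim that the two fields in Eq. (\ref{e.main}) are small or that they depend continuously on $f$, whereas the longer factorization in \cite{HRT} depends smoothly on $f$. The line $M=\R$ is not treated.
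\end{remark}

\subsection{The method}\label{sec.1.2}

Let $g$ be the time one map of a gradient flow. Although $gf$ is close to $g$, it is in general not smoothly conjugate to $g$, because of Mather invariants. We cancel these invariants by varying $f$ in its conjugacy class.

The main tool is Theorem \ref{thm.absorb}. Suppose that on eight successive $g$-iterates of a ball $W$, the map $f$ acts alternately as $t^{-1}$ and $t$, for some $t\neq1$. Then conjugating $f$ changes $gf$, up to conjugacy, by an arbitrary element of $G(W)$. The size of $t$ plays no role. This allows us to magnify a tiny region in which $f$ is nearly a translation, and to spread it over finitely many such chains of balls which together meet every non-fixed orbit of $g$.

Moving a perturbation along orbits is an idea of Mather \cite{Mather}, used on spheres in \cite{BCVW}. We also use the double commutator identity of Anderson \cite{Anderson}. The only deep external input is Thurston's theorem that $G(\R^{n})$ is perfect.

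Sections \ref{sec.2} and \ref{sec.3} contain the algebra common to all three theorems. Sections \ref{sec.4} and \ref{sec.5} prove Theorems \ref{thm.local} and \ref{thm.euclid}. Section \ref{sec.6} proves Theorem \ref{thm.sphere}, where $f$ may be far from the identity everywhere and the chains of balls have to be built in another way. Appendix \ref{sec.7} records the standard facts from differential topology that we need.

\section{Moving perturbations along orbits}\label{sec.2}

\begin{notation}\label{not.bracket}
Suppose that $g\in G$ and that $U$ is an open set for which $U,gU,\dots,g^{l}U$ are pairwise disjoint. For $u_{0},\dots,u_{l}\in G(U)$ let
\[
\langle u_{0},\dots,u_{l}\rangle:=\prod_{j=0}^{l}g^{j}u_{j}g^{-j}.
\]
The factors commute, so this is a homomorphism from $G(U)^{l+1}$ to $G$.
\end{notation}

\begin{lemma}[Telescoping]\label{lem.tel}
Suppose $u_{j},v_{j}\in G(U)$ and $u_{l}\cdots u_{0}=v_{l}\cdots v_{0}$. Put
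\[
a_{j+1}:=v_{j}\cdots v_{0}\,(u_{j}\cdots u_{0})^{-1}\quad\text{and}\quad a:=\langle1,a_{1},\dots,a_{l}\rangle .
\]
Then $g^{-1}ag=\langle a_{1},\dots,a_{l},1\rangle$ and
\begin{equation}
g\,\langle v_{0},\dots,v_{l}\rangle=a\,g\,\langle u_{0},\dots,u_{l}\rangle\,a^{-1}. \label{e.tel}
\end{equation}
\end{lemma}

\begin{proof}
The first identity follows from the definition. Given it, Eq. (\ref{e.tel}) says that $v_{j}a_{j}=a_{j+1}u_{j}$ for $0\leq j\leq l$, where $a_{0}=a_{l+1}=1$. These relations hold by the choice of the $a_{j}$.
\end{proof}

\begin{theorem}[Thurston \cite{Thurston}; see also \cite{HRT}]\label{thm.thurston}
For $n\geq1$, every element of $G(\R^{n})$ is a finite product of commutators of elements of $G(\R^{n})$.
\end{theorem}

The next corollary and its proof are from \cite{BIP,Tsuboi08}.

\begin{corollary}\label{cor.two}
If $W$ is a finite disjoint union of balls, then every $u\in G(W)$ is a product of two commutators in $G(W)$.
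\end{corollary}

\begin{proof}
We may assume that $W=\R^{n}$. Write $u=c_{l}\cdots c_{0}$, where the $c_{j}$ are commutators in $G(U)$ for some bounded open set $U$. Choose a cut-off translation $g\in G(W)$ for which $U,\dots,g^{l}U$ are disjoint. Then $c=\langle c_{0},\dots,c_{l}\rangle$ is a single commutator. Lemma \ref{lem.tel} gives $gu=agca^{-1}$ with $a\in G(W)$, that is, $u=[g^{-1},a]\,aca^{-1}$.
\end{proof}

For perturbations which are uniformly small, no disjointness is required.

\begin{lemma}[Transport]\label{lem.transport}
Let $g\in G$ and let $W$ be open. Let $V_{1},\dots,V_{m}$ be relatively compact open sets such that $g^{n_{i}}(\overline{V}_{i})\subset W$ for some $n_{i}\in\mathbb{Z}$. Then there is a $\delta>0$ with the following property. If $g^{\prime}\in G$ and $c_{i}\in G(V_{i})$ satisfy $\Vert g^{-1}g^{\prime}\Vert_{0}<\delta$ and $\Vert c_{i}\Vert_{0}<\delta$, then
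\[
g^{\prime}c_{1}\cdots c_{m}\,u\sim g^{\prime}\quad\text{for some }u\in G(W).
\]
\end{lemma}

\begin{proof}
Call a map built from $g^{\prime}$ and the $c_{i}$ \emph{small} if its $\Vert\cdot\Vert_{0}$ tends to zero with $\delta$, uniformly in these data. Products and inverses of small maps are small. So are their conjugates by $g^{\pm1}$, since $g^{\pm1}$ are uniformly continuous.

Starting with $u_{0}=1$, we construct small elements $u_{i}\in G(W)$ such that $g^{\prime}c_{1}\cdots c_{i}u_{i}\sim g^{\prime}$. Given $u_{i-1}$, let
\[
H:=g^{\prime}c_{1}\cdots c_{i-1}u_{i-1}\quad\text{and}\quad d_{j}:=H^{j}u_{i-1}^{-1}c_{i}u_{i-1}H^{-j}.
\]
Then $g^{\prime}c_{1}\cdots c_{i}u_{i-1}=Hd_{0}$, and both $g^{-1}H$ and each fixed $d_{j}$ are small. Apply the identity $d_{j}(Hd_{j})d_{j}^{-1}=Hd_{j-1}$ a total of $|n_{i}|$ times. This gives a small $a\in G$ with $Hd_{0}=aHd_{n_{i}}a^{-1}$. The element $w:=ad_{n_{i}}^{-1}a^{-1}$ is small, and $Hd_{0}w=aHa^{-1}\sim g^{\prime}$. Moreover
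\[
w\in G\left(aH^{n_{i}}u_{i-1}^{-1}(V_{i})\right)\subset G(W)
\]
once $\delta$ is small enough. Take $u_{i}:=u_{i-1}w$.
\end{proof}

\section{The absorption theorem}\label{sec.3}

\begin{definition}[Towers]\label{def.tower}
A \textbf{tower} for $g\in G$ is a triple $(U,W,t)$ such that:
\begin{enumerate}
\item $U$ is a finite disjoint union of open sets $U_{i}$, and $W$ is a union of balls $W_{i}\subset U_{i}$, one for each $i$;
\item the sets $U,gU,\dots,g^{7}U$ are pairwise disjoint;
\item $t\in G(U)$ moves at least one point of each $W_{i}$.
\end{enumerate}
The \textbf{twist} and the \textbf{core} of the tower are
\[
\tau:=\langle t^{-1},t,t^{-1},t,t^{-1},t,t^{-1},t\rangle\quad\text{and}\quad\bigcup_{j=0}^{7}\ \bigcup_{|i|\leq2}g^{j}t^{i}W .
\]
\end{definition}

By Lemma \ref{lem.tel}, the twist does not change the conjugacy class of $g$:
\begin{equation}
g\tau=bgb^{-1},\quad\text{where }b=\langle1,t^{-1},1,t^{-1},1,t^{-1},1,t^{-1}\rangle. \label{e.twist}
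\end{equation}

\begin{theorem}[Absorption]\label{thm.absorb}
Let $(U,W,t)$ be a tower for $g$, and let $f$ be a diffeomorphism which agrees with the twist on the core. Then for every $u\in G(W)$ there is an $h\in G(W\cup gW\cup\dots\cup g^{7}W)$ such that
\[
g\,hfh^{-1}\sim gfu .
\]
\end{theorem}

\begin{proof}
Choose an open set $V\subset W$ which meets each $W_{i}$ and satisfies $tV\cap V=\emptyset$. If $\alpha,\beta\in G(V)$, then $t\alpha^{-1}t^{-1}$ commutes with $\alpha$ and $\beta$. This gives Anderson's identity,
\[
[\alpha,\beta]=[[\alpha,t],\beta]=(\alpha t\alpha^{-1})\;t^{-1}\;(\beta t\beta^{-1})\;\left(\beta\alpha\,t^{-1}(\beta\alpha)^{-1}\right).
\]
Any compact subset of $W$ is carried into $V$ by some element of $G(W)$. Hence every commutator in $G(W)$ is a product of $G(W)$-conjugates of $t,t^{-1},t,t^{-1}$, in this order. By Corollary \ref{cor.two}, there are $h_{0},\dots,h_{7}\in G(W)$ such that
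\[
u=v_{7}\cdots v_{0},\quad\text{where }
v_{j}=\begin{cases}h_{j}t^{-1}h_{j}^{-1}&\text{for even }j,\\ h_{j}th_{j}^{-1}&\text{for odd }j.\end{cases}
\]
Let $h:=\langle h_{0},\dots,h_{7}\rangle$ and $(u_{0},\dots,u_{7}):=(t^{-1}u,t,t^{-1},\dots,t)$. Then
\[
\langle v_{0},\dots,v_{7}\rangle=h\tau h^{-1},\qquad\langle u_{0},\dots,u_{7}\rangle=\tau u,\qquad u_{7}\cdots u_{0}=u .
\]
Lemma \ref{lem.tel} therefore gives
\begin{equation}
g\,h\tau h^{-1}=a\,g\tau u\,a^{-1}. \label{e.model}
\end{equation}

To pass from $\tau$ to $f$ we locate the support of $a$. Let $\Gamma:=G(W\cup tW)$. Both $u_{j}$ and $v_{j}$ lie in $t^{-1}\Gamma$ for even $j$, and in $\Gamma t$ for odd $j$. So the partial products $u_{j}\cdots u_{0}$ and $v_{j}\cdots v_{0}$ both lie in $t^{-1}\Gamma$ for even $j$, and in $\Gamma$ for odd $j$. Each $a_{j}$ in Lemma \ref{lem.tel} thus belongs to $\Gamma$ or to $t^{-1}\Gamma t$. It follows that $h$ and $g^{-1}ag$ are supported in
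\[
E:=\bigcup_{j=0}^{7}g^{j}\left(t^{-1}W\cup W\cup tW\right).
\]
The set $\tau^{-1}E$ lies in the core, so $c:=f\tau^{-1}$ is the identity on $E$. Hence $c$ commutes with $h$, and $gcg^{-1}$ commutes with $a$. Multiplying Eq. (\ref{e.model}) on the left by $gcg^{-1}$ yields $g\,hfh^{-1}=a\,gfu\,a^{-1}$.
\end{proof}

\section{A gradient model}\label{sec.4}

In this section and the next, $n\geq2$. We write $B_{R}$ for the open ball of radius $R$ about $0\in\R^{n}$, and $T_{\eps}(y):=y+\eps e_{1}$. The next proposition provides a tower which meets all of the relevant orbits, and whose twist is a single translation on the core.

\begin{proposition}\label{pro.model}
Let $K\subset M$ be compact. There are a connected, relatively compact open set $N\supset K$ and a compactly supported vector field $X$ with the following property. Identify any ball in $N$ with $\R^{n}$ by any chart. Then there are $g\sim e^{X}$, $R>3$, open sets $U$, $W$ and $O\subset B_{R-2}$, and, for all small $\eps>0$, diffeomorphisms $t_{\eps}$ and $\sigma_{\eps}$, such that:
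\begin{enumerate}
\item every point of $N\setminus O$ has a $g$-iterate in $W$;
\item $\sigma_{\eps}\in G(B_{R-2})$, $\Vert\sigma_{\eps}\Vert_{1}\leq C\eps$, $g\sigma_{\eps}\sim g$, and $\sigma_{\eps}=T_{\eps}$ on $O$;
\item $(U,W,t_{\eps})$ is a tower for $g$ whose core lies in $O$, and its twist agrees with $\sigma_{\eps}$ on the core.
\end{enumerate}
Here iterates may be positive or negative, and $C$ is independent of $\eps$.
\end{proposition}

\begin{proof}
\textbf{The field.} Let $\phi:M\rightarrow[0,\infty)$ be a proper Morse function, and use a metric which is Euclidean in Morse charts. For a large regular value $c$, one component $N$ of $\{\phi<c\}$ contains $K$. Let $X$ be a compactly supported field equal to $-\nabla\phi$ near $\overline{N}$. The set $S$ of its zeros in $N$ is finite, and $X$ is linear and hyperbolic near each of them.

Every non-constant flow line which meets $N$ converges to a point of $S$, so it crosses a fixed small sphere about that point. These spheres are compact. Hence there are finitely many closed $(n-1)$-dimensional discs $\Sigma_{i}\subset N\setminus S$, each in a level set of $\phi$, whose interiors together meet all such flow lines. Slide them along the flow to distinct levels, so that they are disjoint. After multiplying $X$ by a small positive constant, the maps $(s,y)\rightarrow e^{sX}(y)$ embed the sets $[0,18]\times\Sigma_{i}$ disjointly in $N\setminus S$. This fixes $X$. For now let $g:=e^{X}$.

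\textbf{The tower.} In these flow box coordinates let
\[
W:=\bigcup_{i}\left[\left(0,\tfrac{2}{3}\right)\cup\left(\tfrac{19}{2},\tfrac{19}{2}+\tfrac{2}{3}\right)\right]\times\operatorname{int}\Sigma_{i}.
\]
The two intervals cover $\R/\mathbb{Z}$. Therefore every point of $N\setminus S$ has a $g$-iterate in $W$. The sets $g^{j}\overline{W}$ with $0\leq j\leq7$ are disjoint. Enlarge each component of $\overline{W}$ slightly to the interior of a disc, and let $U$ be the union of these interiors. We do this so that all the discs, together with their first seven iterates, are pairwise disjoint and lie in $N\setminus S$.

Choose $\chi\in C_{c}^{\infty}(U)$ equal to $1$ near $\overline{W}$, and let $t_{\eps}:=e^{\eps\chi X}$. Then $(U,W,t_{\eps})$ is a tower. In flow box coordinates, its twist $\tau_{\eps}$ is the translation by $\pm\eps e_{1}$ on a fixed neighborhood of each $g^{j}\overline{W}$.

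\textbf{The fixed points.} Choose small discs $D_{p}$ about the points $p\in S$, disjoint from each other and from the sets $g^{j}\overline{U}$, $0\le j\le 7$. In the Morse chart at $p$, the map $g$ is locally a matrix $A$ which does not have $1$ as an eigenvalue. Let $b_{p,\eps}$ be the time $\eps$ map of a field which is supported very near $p$ and equals a constant $v\neq0$ near $p$. Then $[g^{-1},b_{p,\eps}]\in G(\operatorname{int}D_{p})$. On a fixed neighborhood of $p$, this commutator is the translation by $\eps(A^{-1}-I)v\neq0$. Set
\[
\sigma_{\eps}:=\tau_{\eps}\prod_{p\in S}[g^{-1},b_{p,\eps}].
\]
This is a smooth family with $\sigma_{0}=1$, so $\Vert\sigma_{\eps}\Vert_{1}\leq C\eps$. By Eq. (\ref{e.twist}) and the disjointness of supports, $\sigma_{\eps}=[g^{-1},b_{\eps}]$ for some $b_{\eps}\in G$. Hence $g\sigma_{\eps}\sim g$.

\textbf{A single chart.} We now have finitely many disjoint discs in $N$, namely the $D_{p}$ and the components of the $g^{j}\overline{U}$, whose interiors support $\sigma_{\eps}$. Each disc carries a chart. After a linear change of each chart, $\sigma_{\eps}=T_{\eps}$ for all small $\eps$ on a fixed open neighborhood $O$ of $S\cup\bigcup_{j=0}^{7}g^{j}\overline{W}$ inside these discs. The core lies in $O$ when $\eps$ is small.

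We may compose each chart with a translation and with the reflection $y_{2}\rightarrow-y_{2}$, since both commute with $T_{\eps}$. In this way we make the images of the discs disjoint in $\R^{n}$. If $N$ is orientable, we also give each chart the orientation of the prescribed chart $\R^{n}\subset N$. By Theorem \ref{thm.disc}, the resulting embedding of the discs into $\R^{n}\subset N$ extends to an element of $G(N)$. Transport $g,U,W,O,t_{\eps},\sigma_{\eps}$ by this element, and choose $R>3$ so that $B_{R-2}$ contains all the discs.
\end{proof}

\section{Exact logarithms near the identity}\label{sec.5}

Theorems \ref{thm.local} and \ref{thm.euclid} both follow from the next proposition.

\begin{proposition}\label{pro.seq}
Let $K$ and $X$ be as in Proposition \ref{pro.model}. Let $Q$ be either empty or the interior of a disc contained in $K$. Suppose that:
\begin{enumerate}
\item $p_{k}$ are diffeomorphisms supported in $K$ with $\Vert p_{k}\Vert_{1}\rightarrow0$;
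\item $p_{k}(x_{k})\neq x_{k}$, where $x_{k}\rightarrow x_{\infty}\notin\overline{Q}$;
\item $q_{k}\in G(Q)$.
\end{enumerate}
Then $p_{k}q_{k}$ is split by $e^{X}$ for all large $k$.
\end{proposition}

\begin{proof}
If $Q$ is empty, ignore everything below that refers to it. Otherwise let $Q^{+}\subset N\setminus\{x_{\infty}\}$ be a slightly larger concentric disc, with center $z$. Choose a chart $\R^{n}\subset N\setminus Q^{+}$ with origin $x_{\infty}$, and apply Proposition \ref{pro.model} to it. Let
\[
K_{1}:=K\cup Q^{+}\cup\overline{B}_{2R}\subset N .
\]
By item 1 of that proposition, we can cover the compact set $K_{1}\setminus O$ by relatively compact open sets $V_{1},\dots,V_{m}$, each with $g^{n_{i}}(\overline{V}_{i})\subset W$ for some $n_{i}$. Let $V_{m+1}$ be a neighborhood of $z$ with the same property. Choose non-negative $\chi_{i}\in C_{c}^{\infty}(V_{i})$, $1\leq i\leq m$, whose sum is at most $1$ everywhere and equals $1$ on $K_{1}\setminus O$. Let $\delta$ be given by Lemma \ref{lem.transport} for $V_{1},\dots,V_{m+1}$.

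All of these choices precede that of $\eps$. Below, $\eps$ is small, $k\geq k_{0}(\eps)$, and $C$ denotes constants independent of both $\eps$ and $k$. On $\overline{B}_{2R}$, distances in the chart are comparable to those of Notation \ref{not.norm}.

\textbf{Step 1: magnification.} In the chart, write
\[
p_{k}(x_{k})-x_{k}=\eps r_{k}L_{k}e_{1}\quad\text{with }r_{k}>0\text{ and }L_{k}\in SO(n),
\]
and put $A_{k}(y):=x_{k}+r_{k}L_{k}y$. Then $r_{k}\rightarrow0$. The map $\hat{p}_{k}:=A_{k}^{-1}p_{k}A_{k}$ sends $0$ to $\eps e_{1}$, and its derivative tends to $I$ locally uniformly. Thus $\hat{p}_{k}^{\pm1}\rightarrow T_{\eps}^{\pm1}$ in $C^{1}$ on compact sets. Let $\ell_{k}(x):=r_{k}+|x-x_{k}|$. Since $\Vert p_{k}\Vert_{1}\rightarrow0$,
\begin{equation}
|p_{k}(x)-x|\leq C\eps\,\ell_{k}(x)\quad\text{for }x\in N. \label{e.disp}
\end{equation}

There is a $\psi_{k}\in G(B_{2R})$ such that
\begin{equation}
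\psi_{k}A_{k}=1\text{ on }B_{R}\quad\text{and}\quad|\psi_{k\ast}|_{x}\leq C/\ell_{k}(x)\text{ for }x\in N, \label{e.lip}
\end{equation}
where $|\psi_{k\ast}|_{x}$ is the operator norm of the differential at $x$. To construct it, first apply an element of $G(B_{2})$ which equals $L_{k}^{-1}(y-x_{k})$ on $B_{1}$ and is bi-Lipschitz with constant $C$. Then apply the radial map $y\rightarrow\rho(|y|)y/|y|$, where
\[
\rho(s)=s/r_{k}\text{ for }s\leq r_{k}R,\qquad\rho(s)=s\text{ for }s\geq\tfrac{7}{4}R,
\]
and $0<\rho^{\prime}(s)\leq C/(r_{k}+s)$ on $[0,2R]$. Such a $\rho$ is obtained by smoothing the piecewise linear function with corners at $(\frac{5}{4}r_{k}R,\frac{5}{4}R)$ and $(\frac{3}{2}R,\frac{3}{2}R)$. The tangential derivative $\rho(s)/s$ obeys the same bound as $\rho^{\prime}$, which proves Eq. (\ref{e.lip}).

\textbf{Step 2: straightening.} Choose a smooth function $\omega$ on $[0,\eps]$ which is $0$ near $0$ and $1$ near $\eps$. On the slab $0\leq y_{1}\leq\eps$ put
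\[
\vartheta_{k}(y):=(1-\omega(y_{1}))\,y+\omega(y_{1})\,\hat{p}_{k}T_{\eps}^{-1}(y),
\]
and on the slab $j\eps\leq y_{1}\leq(j+1)\eps$ put $\vartheta_{k}:=\hat{p}_{k}^{\,j}\vartheta_{k}T_{\eps}^{-j}$. These formulas agree near the common boundaries of the slabs. For fixed $\eps$, only finitely many slabs meet $\overline{B}_{R}$. So for large $k$ the map $\vartheta_{k}$ is defined and smooth on $\overline{B}_{R}$, it satisfies $\vartheta_{k}T_{\eps}=\hat{p}_{k}\vartheta_{k}$, and it tends to the identity in $C^{1}$.

Cutting off $\vartheta_{k}(y)-y$ gives $\theta_{k}\in G(B_{R})$ with $\theta_{k}=\vartheta_{k}$ on $B_{R-1}$ and $\Vert\theta_{k}\Vert_{1}\rightarrow0$. Let $\kappa\in G(\operatorname{int}Q^{+})$ be a radial map with $|\kappa_{\ast}|\leq C$ which carries $Q$ into the $\eps$-neighborhood of $z$. Then
\[
\Psi:=\kappa\,\theta_{k}^{-1}\psi_{k}\in G
\]
is supported in $K_{1}$ and satisfies
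\begin{equation}
\Psi p_{k}\Psi^{-1}=T_{\eps}\text{ on }B_{R-2}\quad\text{and}\quad|\Psi_{\ast}|_{x}\leq C/\ell_{k}(x)\text{ for }x\in N. \label{e.Psi}
\end{equation}

\textbf{Step 3: fragmentation.} Let $w:=\Psi^{-1}\sigma_{\eps}^{-1}\Psi\,p_{k}$. The map $\Psi^{-1}\sigma_{\eps}^{-1}\Psi$ equals $A_{k}\theta_{k}\sigma_{\eps}^{-1}\theta_{k}^{-1}A_{k}^{-1}$. It therefore moves points by at most $C\eps r_{k}$, and its derivative is within $C\eps$ of the identity. Together with Eq. (\ref{e.disp}) this gives
\begin{equation}
\Vert w\Vert_{1}\leq C\eps\quad\text{and}\quad|w(x)-x|\leq C\eps\,\ell_{k}(x). \label{e.w}
\end{equation}
Moreover $\Psi w\Psi^{-1}$ is supported in $K_{1}\setminus O$, by Eq. (\ref{e.Psi}) and item 2 of Proposition \ref{pro.model}.

Put $\xi_{0}:=0$ and $\xi_{i}:=(\chi_{1}+\dots+\chi_{i})\circ\Psi$. Let $\xi$ be any convex combination of the $\xi_{i}$. By Eqs. (\ref{e.Psi}) and (\ref{e.w}), $|d\xi|_{x}\,|w(x)-x|\leq C\eps$. For small $\eps$, the cut-off map $w^{\xi}$ of Lemma \ref{lem.cut} is therefore a diffeomorphism. The points $x$ and $w^{\xi}(x)$ are joined by a path of length at most $C\eps\ell_{k}(x)$, on which $\ell_{k}\geq\ell_{k}(x)/2$. Hence Eq. (\ref{e.Psi}) gives $\Vert\Psi w^{\xi}\Psi^{-1}\Vert_{0}\leq C\eps$. Define
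\[
c_{i}:=\Psi\,(w^{\xi_{i-1}})^{-1}w^{\xi_{i}}\,\Psi^{-1}\quad(1\leq i\leq m),\qquad c_{m+1}:=\Psi q_{k}\Psi^{-1}=\kappa q_{k}\kappa^{-1}.
\]
For $i\leq m$, moving $\xi$ linearly from $\xi_{i-1}$ to $\xi_{i}$ gives an isotopy from $1$ to $c_{i}$ supported in $\supp\chi_{i}$. So for small $\eps$ and all $i\leq m+1$, we have $c_{i}\in G(V_{i})$ and $\Vert c_{i}\Vert_{0}\leq C\eps$. Since $w^{\xi_{0}}=1$ and $w^{\xi_{m}}=w$,
\begin{equation}
f:=\Psi\,p_{k}q_{k}\,\Psi^{-1}=\sigma_{\eps}\,c_{1}\cdots c_{m+1}. \label{e.frag}
\end{equation}

\textbf{Step 4: absorption.} Fix $\eps$ so small that all of the above holds and $C\eps<\delta$. Apply Lemma \ref{lem.transport} to Eq. (\ref{e.frag}) with $g^{\prime}=g\sigma_{\eps}$. We obtain $u\in G(W)$ such that
\[
gfu\sim g\sigma_{\eps}\sim g .
\]
On $O$ we have $f=T_{\eps}=\sigma_{\eps}$, so $f$ agrees with the twist of $(U,W,t_{\eps})$ on its core. Theorem \ref{thm.absorb} now gives an $h\in G$ with $g\,hfh^{-1}\sim gfu\sim g$. Thus $p_{k}q_{k}$ is split by $g$, and hence by $e^{X}$.
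\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.local}]
Take $X$ from Proposition \ref{pro.model}. If no $\eta$ works, there are diffeomorphisms $p_{k}$ supported in $K$, with $\Vert p_{k}\Vert_{1}\rightarrow0$, none of which is split by $e^{X}$. The identity is split by $e^{X}$, so each $p_{k}$ moves some point $x_{k}\in K$. Along a subsequence the $x_{k}$ converge. This contradicts Proposition \ref{pro.seq} with $Q=\emptyset$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.euclid}]
The complement of the closed negative $y_{1}$-axis is a ball. Hence the half shell $\{y_{1}\geq0,\ 2\leq|y|\leq4\}$ lies in the interior $Q$ of a disc which does not contain $0$. Take $X$ from Proposition \ref{pro.model} for $K=\overline{B}_{3}\cup\overline{Q}$.

Let $1\neq f\in G(\R^{n})$. On any compact set, a translation or a dilation agrees with an element of $G$. So conjugation by such maps preserves the conjugacy class of $f$ in $G$. After a translation we may assume that
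\[
0\in\supp f\subset\{y_{1}\geq0\}.
\]
Then $f(0)=0$ and $f^{\prime}(0)=I$. The conjugates $f_{k}(y):=kf(y/k)$ therefore tend to the identity in $C^{1}$ on compact sets. Choose $\chi\in C_{c}^{\infty}(B_{3})$ equal to $1$ on $B_{2}$, and let
\[
p_{k}(y):=y+\chi(y)\left(f_{k}(y)-y\right).
\]
For large $k$ we have $p_{k}\in G(B_{3})$, and $\Vert p_{k}\Vert_{1}\rightarrow0$. Since $0\in\supp p_{k}$, there are $x_{k}\rightarrow0$ with $p_{k}(x_{k})\neq x_{k}$.

The map $p_{k}^{-1}f_{k}\in G$ is the identity on $B_{2}\cup\{y_{1}\leq0\}$. Conjugate it by a radial element of $G$ which is the identity on $B_{3}$ and carries its support into $B_{4}$. This conjugation fixes $p_{k}$. We conclude that $f\sim p_{k}q_{k}$, where $q_{k}\in G$ is supported in the half shell. By Lemma \ref{lem.pi0}, $q_{k}\in G(Q)$, and Proposition \ref{pro.seq} applies.
\end{proof}

\section{Exact logarithms on spheres}\label{sec.6}

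In this section $M=S^{n}$ with $n\geq1$. We first write $f=H^{-1}F$, where each factor has one source and one sink. We then improve the factors by the moves
\begin{equation}
(F,H)\longrightarrow(\gamma F,\gamma H)\quad\text{with }\gamma\in G, \label{e.move}
\end{equation}
which do not change $H^{-1}F$.

\subsection{Polar diffeomorphisms}\label{sec.6.1}

\begin{definition}\label{def.polar}
A diffeomorphism $F$ of $S^{n}$ is \textbf{polar} if it has two fixed points, a source and a sink, such that:
\begin{enumerate}
\item every other orbit tends to the sink in forward time and to the source in backward time;
\item in some chart centered at each fixed point, $F(x)=\lambda Lx$ near $0$, where $L\in SO(n)$, $\lambda>1$ at the source, and $0<\lambda<1$ at the sink.
\end{enumerate}
A compact set $E$ is \textbf{wandering} for $F$ if the sets $F^{j}E$, $j\in\mathbb{Z}$, are pairwise disjoint.
\end{definition}

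Every non-fixed point of a polar map has a wandering neighborhood.

\begin{lemma}\label{lem.wander}
Let $E$ be wandering for a polar map $F$. Let $\gamma$ be a finite product of diffeomorphisms, each supported in one of the sets $F^{j}E$. Then $\gamma F$ and $F\gamma$ are polar. They have the same fixed points and the same iterates of $E$ as $F$.
\end{lemma}

\begin{proof}
The map $\gamma$ preserves each $F^{j}E$ and is the identity near the fixed points. So the new maps send $F^{j}E$ onto $F^{j+1}E$, and each of their orbits meets $\supp\gamma$ only finitely often. Both ends of such an orbit are then ends of orbits of $F$.
\end{proof}

The next lemma concentrates the whole difference between a polar map and the dilation near the fixed points.

\begin{lemma}[Repair]\label{lem.repair}
Let $F\in G$ be polar, and let $P_{-}$ and $P_{+}$ be disjoint open neighborhoods of its source and sink. Then $\gamma F\sim\Delta$ for some $\gamma\in G(P_{-}\cup P_{+})$ which fixes the source and the sink.
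\end{lemma}

\begin{proof}
We may assume that $P_{\pm}$ are interiors of discs. Near the source, write $F(x)=\lambda e^{J}x$ with $J$ skew-symmetric. On a very small ball $|x|\leq s_{0}$, replace $F$ by
\[
F^{\prime}(x):=\alpha(|x|)\,e^{\omega(|x|)J}\,x/|x| .
\]
Here $\alpha^{\prime}>0$ and $\alpha(s)>s$ for $s>0$. The pair $(\alpha(s),\omega(s))$ equals $(2s,0)$ near $0$ and $(\lambda s,1)$ near $s_{0}$. Then $F^{\prime}$ is polar. Linear interpolation of $(\alpha,\omega)$ to $(\lambda s,1)$ shows that $F^{\prime}F^{-1}\in G(P_{-})$.

Let $p$ be the sink. Extend the linearizing chart at the source by the rule $\varphi(2x)=F^{\prime}\varphi(x)$. This gives a diffeomorphism $\varphi:\R^{n}\rightarrow S^{n}\setminus\{p\}$. After composing with a reflection of $\R^{n}$, we may assume that it preserves orientation. Choose $\rho$ such that $\varphi(B_{\rho})\supset S^{n}\setminus P_{+}$. By Theorem \ref{thm.disc} there is an $a\in G$ equal to $\varphi$ on $\overline{B}_{\rho}$. Since the complement of this disc is connected, we may also arrange that $a(\infty)=p$.

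The map $a\Delta a^{-1}(F^{\prime})^{-1}\in G$ fixes $p$ and is the identity on $\varphi(B_{\rho})$. By Lemma \ref{lem.pi0} it belongs to $G(P_{+})$. So $\gamma:=a\Delta a^{-1}F^{-1}$ has the required properties.
\end{proof}

\subsection{Repairing both factors}\label{sec.6.2}

Repairing one factor by a move (\ref{e.move}) disturbs the other. The disturbance can be absorbed if one orbit of $H$ passes through both fixed points of $F$.

\begin{proposition}\label{pro.pair}
Let $F,H\in G$ be polar. Suppose that $H^{m}(p_{0})=p_{1}$ for some $m\geq1$, where $p_{0}$ and $p_{1}$ are the two fixed points of $F$ in either order. Then $H^{-1}F$ is split by $\Delta$.
\end{proposition}

\begin{proof}
\textbf{Step 1: matching the germs.} The point $p_{0}$ is not fixed by $H$. Choose a ball $V_{0}\ni p_{0}$ whose closure is wandering for $H$, and let $V_{j}:=H^{j}V_{0}$. Apply Lemma \ref{lem.repair} to $F$ inside $V_{0}\cup V_{m}$, and make the move (\ref{e.move}). By Lemma \ref{lem.wander}, the hypotheses and the sets $V_{j}$ are preserved. So we may assume that $F\sim\Delta$.

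Let $\phi:=H^{m}$. The germs at $p_{0}$ of $F$ and of $\phi^{-1}F^{-1}\phi$ are conjugate to the same one of the maps $x\rightarrow2^{\pm1}x$. These maps commute with reflections, so the two germs are conjugate by an orientation preserving germ. By Theorem \ref{thm.disc}, this is the germ of some $a\in G(V^{\prime})$, where $V^{\prime}$ is an arbitrarily small ball about $p_{0}$. Take $V'$ so small that $\gamma:=[a,F]\in G(V_{0})$, and make the move (\ref{e.move}). This leaves $H$ polar, and unchanged on $V_{0}\cup\dots\cup V_{m-1}$. Write $g$ for the new $F$. We have reached a pair $(g,H)$ such that
\begin{equation}
g\sim\Delta,\qquad H^{m}=\phi\text{ on }V_{0},\qquad g\phi g=\phi\text{ on }P, \label{e.germ}
\end{equation}
where $P\subset V_{0}$ is an open neighborhood of $p_{0}$.

\textbf{Step 2: inserting a tower.} Let $z_{1},z_{2}$ be the fixed points of $H$. They lie in no $\overline{V}_{j}$, so they are not fixed by $g$, and their $g$-orbits accumulate at $p_{0}$. Take two small balls about suitable points of these orbits, and let $W$ be their union. This gives a tower $(W,W,t)$ for $g$ such that $W$ meets both orbits and $g^{j}W\subset P$ for $0\leq j\leq8$. Let $\tau$ be its twist and $E=W\cup\dots\cup g^{7}W$ its core.

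The move (\ref{e.move}) by $g\tau g^{-1}\in G(P)$ produces a pair $(g^{\prime},H^{\prime})$ with $g^{\prime}=g\tau$. The map $H^{\prime}$ is polar with fixed points $z_{1},z_{2}$. By Eq. (\ref{e.twist}), $g^{\prime}=bgb^{-1}$, where $b$ is the identity on $W\cup\{z_{1},z_{2}\}$. Thus $g^{\prime}\sim\Delta$, and each $z_{i}$ has a $g^{\prime}$-iterate in $W$.

\textbf{Step 3: repairing the second factor.} By Lemma \ref{lem.repair} there is a $\gamma=\gamma_{1}\gamma_{2}$ with $\gamma H^{\prime}\sim\Delta$, where $\gamma_{i}\in G(P_{i})$ and $P_{i}$ is as small a neighborhood of $z_{i}$ as we like. In particular we take $P_{i}$ disjoint from $V_{0}\cup\dots\cup V_{m}$. Let
\[
H_{1}:=\gamma H^{\prime}\sim\Delta\quad\text{and}\quad F_{1}:=\gamma g^{\prime}=g^{\prime}c_{1}c_{2},\quad\text{where }c_{i}:=(g^{\prime})^{-1}\gamma_{i}g^{\prime}.
\]
If the $P_{i}$ are small enough, Lemma \ref{lem.transport} applies with $g^{\prime}$ in both roles. It gives $u\in G(W)$ such that $F_{1}u\sim g^{\prime}\sim\Delta$.

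The map $f_{1}:=g^{-1}F_{1}=g^{-1}\gamma g\tau$ agrees with $\tau$ on $E$, because $\gamma$ is the identity on $gE\subset P$. By Theorem \ref{thm.absorb}, there is an $h\in G(E)$ with $g\,hf_{1}h^{-1}\sim F_{1}u\sim\Delta$. Conjugating by $h^{-1}$, we find
\begin{equation}
F_{2}:=w_{0}F_{1}\sim\Delta,\quad\text{where }w_{0}:=h^{-1}ghg^{-1}\in G(V_{0}). \label{e.F2}
\end{equation}

\textbf{Step 4: compensating at $p_{1}$.} Let $w_{1}:=\phi w_{0}^{-1}\phi^{-1}\in G(V_{m})$. Our last move is by $w_{1}w_{0}$. The map $H_{1}$ agrees with $H$ on $V_{0}\cup\dots\cup V_{m-1}$. So in Notation \ref{not.bracket}, taken for $H_{1}$ and $V_{0}$,
\[
w_{1}w_{0}=\langle w_{0},1,\dots,1,w_{0}^{-1}\rangle .
\]
Lemma \ref{lem.tel} now gives
\[
w_{1}w_{0}H_{1}\sim H_{1}w_{1}w_{0}\sim H_{1}\sim\Delta .
\]

For the other factor, put $k:=(\phi g)h(\phi g)^{-1}$. By Eq. (\ref{e.germ}), $gkg^{-1}=\phi h\phi^{-1}$, and hence $w_{1}=k^{-1}\,gkg^{-1}$. The support of $k$ lies in $\phi gE$, and $g(\phi gE)=\phi E$. Both of these sets lie in $V_{m}$, where $\tau$, $\gamma$ and $w_{0}$ are the identity. So $F_{2}=w_{0}\gamma g\tau$ agrees with $g$ on $\phi gE$, which gives $gkg^{-1}=F_{2}kF_{2}^{-1}$. By Eq. (\ref{e.F2}),
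\[
w_{1}w_{0}F_{1}=w_{1}F_{2}=k^{-1}F_{2}k\sim\Delta .
\]
Both members of the final pair are conjugate to $\Delta$.
\end{proof}

\subsection{M\"{o}bius models}\label{sec.6.3}

It remains to find a pair as in Proposition \ref{pro.pair}. We let $PSL_{2}(\R)$, and $PSL_{2}(\mathbb{C})$ when $n\geq2$, act on $S^{n}$ by Poincar\'{e} extension. These actions take values in $G$ and carry round discs to round discs. A M\"{o}bius map for which $\operatorname{tr}^{2}/\det\notin[0,4]$ is conjugate to $z\rightarrow\lambda z$ with $|\lambda|\neq1$, so its extension is polar.

\begin{proof}[Proof of Theorem \ref{thm.sphere}]
The case $f=1$ is trivial. There are three others.

\textbf{Case 1: $f^{2}\neq1$.} Let
\[
\sigma(z):=1-\frac{1}{z},\qquad F_{0}(z):=\frac{z}{16},\qquad H(z):=F_{0}\sigma^{-1}(z)=\frac{1}{16(1-z)} .
\]
For $H$ we have $\operatorname{tr}^{2}/\det=16$, so $H$ is polar. Also $H(\infty)=0$. Let $D:=\{|x|\leq1/3\}$. Then $\sigma D=\{|x-e_{1}|\geq3\}\cup\{\infty\}$, and $\sigma^{2}D$ is the round disc with diameter $[3/4,3/2]$. These three discs are disjoint.

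Choose $x$ with $f^{2}(x)\neq x$. Then $x,f(x),f^{2}(x)$ are distinct. Embed $D$ as a small disc about $x$ by an orientation preserving map $j$. Extend $j$ to an embedding of $D\cup\sigma D\cup\sigma^{2}D$ by requiring that $j\sigma=fj$ on $D\cup\sigma D$. By Theorem \ref{thm.disc}, $j$ extends to an element of $G$. If $n=1$ and the cyclic orders do not match, we first conjugate $f$ by $x\rightarrow-x$. This reflection normalizes $G$ and commutes with $\Delta$, so it does not affect the conclusion.

We may thus assume that $f=\sigma$ on $D\cup\sigma D$. Then $\sigma^{-1}f$ is supported in $\{1/3\leq|x|\leq4\}$, which is wandering for $F_{0}$. By Lemma \ref{lem.wander}, the map
\[
F:=Hf=F_{0}\,\sigma^{-1}f
\]
is polar with fixed points $0$ and $\infty$. Proposition \ref{pro.pair} applies with $m=1$.

\textbf{Case 2: $f^{2}=1\neq f$ and $n\geq2$.} Let $\lambda:=i/100$ and
\[
\sigma(z):=\lambda+\frac{\lambda(\lambda-1)}{z-\lambda},\qquad F_{0}(z):=\lambda z,\qquad H(z):=F_{0}\sigma(z)=\frac{\lambda^{2}(z-1)}{z-\lambda}.
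\]
For $H$ we have $\operatorname{tr}^{2}/\det=1-\lambda\notin\R$, so $H$ is polar. Also $H(0)=\lambda$ and $H^{2}(0)=\infty$. With $s:=|\lambda(\lambda-1)|^{1/2}$, the involution $\sigma$ exchanges the disjoint discs
\[
D:=\{|x-\lambda|\leq s/2\}\quad\text{and}\quad\sigma D=\{|x-\lambda|\geq2s\}\cup\{\infty\}.
\]
Embed $D$ as a small disc about a point moved by $f$, and argue as in Case 1. Since $f$ and $\sigma$ are both involutions, we may assume that $f=\sigma$ on $D\cup\sigma D$. Then $\sigma f$ is supported in $\{0.03\leq|x|\leq0.3\}$, which is wandering for $F_{0}$. Hence $F:=Hf=F_{0}\,\sigma f$ is polar with fixed points $0$ and $\infty$. Proposition \ref{pro.pair} applies with $m=2$.

\textbf{Case 3: $f^{2}=1\neq f$ and $n=1$.} Such an $f$ has no fixed points. Any two such involutions are conjugate in $G$, by a lift of an orientation preserving diffeomorphism between their quotient circles. So we may take $f(z)=(3z-10)/(z-3)$. Then $\Delta f(z)=(6z-20)/(z-3)$ has trace $3$ and determinant $2$, as does $\Delta$. Therefore $\Delta f\sim\Delta$, already in $PSL_{2}(\R)$.
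\end{proof}

\section{Appendix: Facts from differential topology}\label{sec.7}

\subsection{Discs and isotopies}\label{sec.7.1}

\begin{theorem}[Disc theorem; {\cite{Palais}, \cite[Chapter 8]{Hirsch}}]\label{thm.disc}
Let $j_{0}$ and $j_{1}$ be embeddings of a disjoint union of $l$ closed $n$-dimensional discs into a connected $n$-manifold $N$ without boundary. If $N$ is orientable, assume that they induce the same orientation on each disc. Assume also that $n\geq2$, or that $l=1$, or that $N$ is a circle and the two cyclic orders agree. Then $j_{1}=aj_{0}$ for some $a\in G(N)$.
\end{theorem}

\begin{lemma}\label{lem.pi0}
Let $M$ be $\R^{n}$ or $S^{n}$, and let $Q$ be the interior of a disc in $M$. If $f\in G$ has compact support in $Q$, then $f\in G(Q)$.
\end{lemma}

\begin{proof}
By Theorem \ref{thm.disc} we may assume that $Q=B_{1}$. For $M=\R^{n}$, conjugate a compactly supported isotopy from $1$ to $f$ by a radial diffeomorphism $\R^{n}\rightarrow B_{1}$ which is the identity near $\supp f$. For $M=S^{n}$, use the standard splitting
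\[
\mathrm{Diff}(S^{n})\simeq O(n+1)\times\mathrm{Diff}(D^{n}\ \mathrm{rel}\ \partial D^{n}),
\]
for which see \cite[Appendix]{Hatcher}. It shows that $\pi_{0}\mathrm{Diff}_{c}(\R^{n})\rightarrow\pi_{0}\mathrm{Diff}(S^{n})$ is injective. So $f\in G(\R^{n})$, and the first case applies.
\end{proof}

\subsection{Cutting off a diffeomorphism}\label{sec.7.2}

Let $\pi$ be the nearest point retraction onto $M$, defined near $M$ in the Euclidean space of Notation \ref{not.norm}.

\begin{lemma}\label{lem.cut}
For each compact $K_{1}\subset M$ there are constants $C,\eta_{0}>0$ with the following property. Let $w$ be a diffeomorphism supported in $K_{1}$, let $\xi:M\rightarrow[0,1]$ be smooth, and suppose that
\[
\beta:=\Vert w\Vert_{1}+\sup_{x\in M}|d\xi|_{x}\,|w(x)-x|<\eta_{0}.
\]
Then
\[
w^{\xi}(x):=\pi\big(x+\xi(x)(w(x)-x)\big)
\]
is a diffeomorphism. Moreover $x$ is joined to $w^{\xi}(x)$ by a path in $M$ of length at most $C|w(x)-x|$.
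\end{lemma}

\begin{proof}
The retraction $\pi$ is smooth near $K_{1}$, and its differential is the identity on $TM$. The chain rule therefore gives $\Vert w^{\xi}\Vert_{1}\leq C\beta$. A smooth map which is the identity outside $K_{1}$ and is sufficiently $C^{1}$-close to the identity is a diffeomorphism \cite[Chapter 2]{Hirsch}. For the path, take $s\rightarrow w^{s\xi}(x)$ with $0\leq s\leq1$.
\end{proof}

\end{document}
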